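\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\cS}{\mathcal S}

\title{Proof of the Large-Order Prediction for the Free Energies\\ of Polynomial Spectral Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F_g$ be the genus $g$ free energy that topological recursion assigns to the curve $y^2=Q(x)$ with kernel $B$, where $Q$ is a polynomial of degree at least three with simple roots. Suppose that $Q\,dx^2$ has a unique shortest saddle connection, with cycle $\gamma$ and period $A$. We prove that
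$F_g\sim (2\pi^2)^{-1}(2g-2)!\,A^{2-2g}\exp\bigl(\frac12\oint_\gamma\oint_\gamma B\bigr)$ as $g\to\infty$. This confirms for these curves the large-order behavior predicted in the theory of matrix models and topological strings.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{spectral curve} $\cS=(\Sigma,x,y,B)$ consists of a Riemann surface $\Sigma$, holomorphic functions $x,y$ on $\Sigma$, and a \emph{kernel} $B$. A kernel is a symmetric bidifferential whose only pole is a double pole on the diagonal, with leading coefficient $1$. We assume that $dx$ has finitely many zeros, that they are simple, and that $dy$ does not vanish at them. They are called \emph{ramification points}. Near each of them, $\sigma$ denotes the involution that preserves $x$.

The \emph{topological recursion} of Eynard and Orantin~\cite{EO} starts from $\omega_{0,2}=B$ and defines
\[
\omega_{g,n+1}(z_0,J)=\sum_a\Res_{z=a}
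\frac{\int_{\sigma z}^{z}B(z_0,\cdot)}{2\,(y(z)-y(\sigma z))\,dx(z)}
\Bigl(\omega_{g-1,n+2}(z,\sigma z,J)
+{\sum}'\omega_{g_1,|J_1|+1}(z,J_1)\,\omega_{g_2,|J_2|+1}(\sigma z,J_2)\Bigr).
\]
Here $a$ runs over the ramification points, and the inner sum is over $g_1+g_2=g$ and $J_1\sqcup J_2=J$, omitting terms that contain $\omega_{0,1}$. For $g\ge2$, the \emph{free energy} is
\begin{equation}\label{eq:F}
F_g=\omega_{g,0}=\frac1{2-2g}\sum_a\Res_{z=a}\Phi(z)\,\omega_{g,1}(z),
\qquad d\Phi=y\,dx.
\end{equation}

For suitable curves, the $F_g$ are the coefficients in the genus expansion of a matrix model or a topological string. Shenker~\cite{Sh} argued that such coefficients grow like $(2g)!$. Mari\~no, Schiappa, and Weiss~\cite{MSW} related the precise growth to instantons, and Drukker, Mari\~no, and Putrov~\cite{DMP} proposed that the instanton actions are periods of $y\,dx$. Couso-Santamar\'ia, Edelstein, Schiappa, and Vonk~\cite{CESV} and Gu and Mari\~no~\cite{GM} derived conjectural large-order formulas from the holomorphic anomaly equations. Iwaki and Mari\~no~\cite{IM} developed this picture for the elliptic curve of the first Painlev\'e equation.

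Much less has been proved. Borot, Eynard, and Giacchetto~\cite{BEG} established a factorial upper bound for general spectral curves. Exact asymptotics are known for certain curves of genus zero. For curves of hypergeometric type there are closed formulas~\cite{IKT,IK}. The correlators of the Airy curve were treated by Aggarwal~\cite{Ag} and by Eynard et al.~\cite{EGGGL}. The Weil--Petersson curve was treated by Mirzakhani and Zograf~\cite{MZ}, up to a constant recently determined by Liu and Xu~\cite{LX} and by Wang et al.~\cite{W}. We know of no earlier proof of the prediction for a curve of positive genus.

We study the curves $y^2=Q(x)$, where $Q$ is a polynomial of degree $N\ge3$ with simple roots and $B$ is any kernel on the compactified curve. They have genus $\lfloor (N-1)/2\rfloor$, and they include the Painlev\'e~I curve and the smooth curves of multi-cut matrix models with polynomial potential. Give $\mathbb C$ the metric $2|Q(x)|^{1/2}|dx|$. A \emph{saddle connection} is a geodesic segment that joins two roots and contains no other root. It lifts to a closed cycle $\gamma$ on the curve, and its length is $|A|$, where $A=\oint_\gamma y\,dx$. With $b_{2g}$ the Bernoulli numbers, put
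\begin{equation}\label{eq:G}
G_g(A)=\frac{b_{2g}}{2g(2g-2)}\Bigl(\frac{A}{2\pi i}\Bigr)^{2-2g}
=\frac{(2g-1)\,(2g-3)!}{2\pi^2A^{2g-2}}\sum_{k\ge1}k^{-2g}.
\end{equation}

\begin{theorem}\label{thm:main}
Suppose that $Q$ has a unique shortest saddle connection, with cycle $\gamma$ and period $A$. Then, for every kernel $B$ on the compactified curve,
\[
F_g\sim\frac{(2g-2)!}{2\pi^2A^{2g-2}}\,
\exp\Bigl(\frac12\oint_\gamma\oint_\gamma B\Bigr)\qquad(g\to\infty).
\]
If $B$ has zero periods on the $\alpha$-cycles of a symplectic basis with $\alpha_1=\gamma$, then there is $\theta<1$ such that $F_g=G_g(A)\bigl(1+O(\theta^g)\bigr)$.
\end{theorem}

The proof also gives a geometric growth constant for every spectral curve. Near a ramification point $a$ there is a coordinate $\zeta_a$ with
\[
\zeta_a\circ\sigma=-\zeta_a,\qquad (y-y\circ\sigma)\,dx=2\zeta_a^2\,d\zeta_a .
\]
If its inverse extends to a holomorphic injection of $\{|\zeta|<R\}$ into $\Sigma$, we call the image the \emph{flat disk} at $a$ of radius $2R^3/3$. Let $\ell(\cS)$ be the supremum of the numbers $L$ with the following property: whenever $\rho_a>0$ and $\sum_a\rho_a\le L$, the flat disks of radii $\rho_a$ exist and are pairwise disjoint.

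\begin{theorem}\label{thm:bound}
For every spectral curve $\cS$ and every $0<L<\ell(\cS)$, we have $F_g=O\bigl((2g-2)!\,L^{2-2g}\bigr)$.
\end{theorem}

Our method follows the proof by Liu and Tang~\cite{LT} of Stanley's conjecture on the Birkhoff polytope. They normalize a sequence of holomorphic functions, identify its limit on a small set, bound it through an expansion with positive weights, and apply Vitali's theorem. Here the variable is the spectral curve, the small set is a neighborhood of a nodal curve, and the weights are intersection numbers. Liu and Xu~\cite{LX} also carry an asymptotic formula along a family of spectral curves, by estimating logarithmic derivatives.

Section~\ref{sec:conv} proves Theorem~\ref{thm:bound} and a convergence theorem for general families of spectral curves. Section~\ref{sec:proof} connects each curve of Theorem~\ref{thm:main} to a nodal one and completes the proof.

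\section{Convergence of the normalized free energies}\label{sec:conv}

Let $(\cS_s)_{s\in M}$ be a holomorphic family of spectral curves over a connected complex manifold, and let $A$ be a nowhere zero holomorphic function on $M$. We call this a \emph{conifold family} if $M$ contains a set $V\setminus D$ of the following kind. The set $V$ is a ball with center $s_0$, the function $A$ extends holomorphically to $V$, its zero set $D$ contains $s_0$, and the following hold for $s\in V\setminus D$.
\begin{enumerate}
\item The surface $\Sigma_s$ contains a double cover $(y-y_s(x))^2=Q_s(x)$ of a fixed disk in the $x$-plane. The functions $y_s$ and $Q_s$ are holomorphic in $x$ and $s\in V$, and $Q_{s_0}$ has a single zero $x_0$, which is double. We have $A=\oint_\gamma y\,dx$, where $\gamma$ lifts a loop around the two zeros of $Q_s$.
\item The other ramification points have flat disks of a fixed radius, disjoint from each other and from this double cover.
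\item We have $\oint_\gamma B(\cdot,z)=0$. In the coordinates $x$ and $\zeta_a$, the kernel $B$ is bounded uniformly in $s$ on pairs of points of these pieces that stay away from each other and from $x_0$.
\end{enumerate}
The \emph{normalized free energies} are the holomorphic functions
\[
f_g(s)=\frac{F_g(\cS_s)}{G_g(A(s))}-1\qquad(s\in M).
\]
The goal of this section is the following result.

\begin{theorem}\label{thm:family}
Suppose that a conifold family satisfies $|A(s)|\le\ell(\cS_s)$ for all $s\in M$. Then for each compact $K\subset M$ there is $\theta<1$ such that $\sup_K|f_g|=O(\theta^g)$.
\end{theorem}

Our bound on $f_g$ will be $e^{o(g)}$ rather than $O(1)$, so we need a standard variant of Vitali's theorem.

\begin{lemma}\label{lem:vitali}
Let $f_g$ be holomorphic on a connected complex manifold $M$, and write $\|E\|=\limsup_g\sup_E|f_g|^{1/g}$ for $E\subset M$. Suppose that $\|K\|\le1$ for every compact $K$, and that $\|U\|<1$ for some nonempty open $U$. Then $\|K\|<1$ for every compact $K$.
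\end{lemma}

\begin{proof}
Call a point good if it has a neighborhood $U$ with $\|U\|<1$. Consider closed coordinate balls $E_1\subsetneq E_2\subsetneq E_3$ centered at a good point, with $\|E_1\|<1$. Hadamard's three-circles theorem on complex lines through the center gives $\|E_2\|\le\|E_1\|^\lambda\|E_3\|^{1-\lambda}<1$ for some $0<\lambda<1$. So all interior points of $E_3$ are good. The set of good points is therefore closed. It is also open and nonempty, so it equals $M$. A finite cover of $K$ finishes the proof.
\end{proof}

\subsection{Graph expansions}

A \emph{stable graph} $\Gamma$ is a connected graph, with loops and multiple edges allowed, whose vertices carry genera $g_v\ge0$ such that $\chi_v:=2g_v-2+n_v\ge1$. Here $n_v$ is the valence. The genus $g$ of $\Gamma$ is given by $\sum_v\chi_v=2g-2$, and $e(\Gamma)$ is its number of edges.

The stable correlators and the $F_g$ depend only on the germs of $\sigma$, $(y-y\circ\sigma)\,dx$, and $B$ at the ramification points. Hence we may replace $(x,y)$ by $(\zeta_a^2/2,\zeta_a)$ near $a$. The \emph{Airy kernel} is $d\zeta_a\,d\zeta_a'/(\zeta_a-\zeta_a')^2$ when both points lie near the same $a$, and zero otherwise. By the Witten--Kontsevich theorem, its free energies vanish, and its correlators at each $a$ are
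\begin{equation}\label{eq:airy}
(-1)^n\sum_{d_1+\dots+d_n=3g-3+n}c_g(d)\prod_{i=1}^n\frac{d\zeta_i}{\zeta_i^{2d_i+2}},
\qquad
c_g(d)=\prod_{i=1}^n(2d_i+1)!!\int_{\overline{\mathcal M}_{g,n}}\psi_1^{d_1}\cdots\psi_n^{d_n}.
\end{equation}

\begin{lemma}[Change of kernel]\label{lem:graph}
Let $B$ and $B'$ be kernels near the ramification points, and write $B-B'=d_1d_2\Psi$ with $\Psi$ symmetric and holomorphic. For $g\ge2$,
\begin{equation}\label{eq:graph}
F_g[B]=\sum_\Gamma\frac1{|\Aut\Gamma|}\,\Res
\prod_{\text{edges }\{h,h'\}}\Psi(z_h,z_{h'})\prod_v\omega_{g_v,n_v}[B']\bigl((z_h)_{h\in v}\bigr).
\end{equation}
The sum is over stable graphs of genus $g$. There is one variable $z_h$ for each half-edge, and $\Res$ sums the residues at all ramification points in each variable.
\end{lemma}

\begin{proof}
First let $B'$ be the Airy kernel. The theorem of Eynard~\cite{Ey} and of Dunin-Barkowski, Orantin, Shadrin, and Spitz~\cite{DOSS}, applied in the coordinates $\zeta_a$, says that the same sum over graphs with $n\ge1$ labeled legs gives the principal parts of $\omega_{g,n}[B]$. Insert the case $n=1$ into \eqref{eq:F}, and apply the dilaton equation
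$\Res\Phi\,\omega_{h,n+1}=(2-2h-n)\,\omega_{h,n}$ at the vertex that carries the leg. Trivalent vertices of genus zero then contribute nothing. Each graph without legs receives the factor $-\sum_v\chi_v=2-2g$, which proves \eqref{eq:graph} in this case.

By Wick's formula, these identities for all $n\ge0$ say the following. The partition function of $B$ is obtained from that of the Airy kernel by applying $\exp(\frac12\sum\Psi_{\mu\nu}\partial_\mu\partial_\nu)$, where the $\Psi_{\mu\nu}$ are the Taylor coefficients of $\Psi$. Such operators compose by adding their coefficients, so the formula holds for every $B'$.
\end{proof}

\begin{lemma}\label{lem:airy}
With $\chi=2g-2+n$, we have $0\le c_g(d)\le3^n\,\chi!\,(3/2)^\chi$.
\end{lemma}

\begin{proof}
The intersection numbers are nonnegative. Aggarwal~\cite[Proposition~1.2]{Ag} proved, for all $g\ge0$ and $n\ge1$, that
\[
c_g(d)\le\Bigl(\frac32\Bigr)^{n-1}\frac{(6g-5+2n)!!}{24^g\,g!}.
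\]
Now use $(6g-5+2n)!!\le2^{\chi+g}(\chi+g)!$, then $\binom{\chi+g}{g}\le(3/2)^\chi3^g$, and finally $4^{-g}=2^{n-2-\chi}$.
\end{proof}

Suppose that the vertices of $\Gamma$ are colored with $r$ colors. Let $\chi(a)$ be the sum of $\chi_v$ over the vertices of color $a$, and put $\mu(\Gamma)=\prod_a\chi(a)!\big/\prod_v\chi_v!$.

\begin{lemma}\label{lem:sum}
For each $\Lambda\ge1$ and $r\ge1$, the sum
\[
\sum_\Gamma\frac{\Lambda^{e(\Gamma)}}{|\Aut\Gamma|\,\mu(\Gamma)}
\]
over colored stable graphs with prescribed values $\chi(a)$ is bounded by a constant depending only on $\Lambda$ and $r$. If $r=1$, the graphs with at least two vertices contribute $O(g^{-1/8})$.
\end{lemma}

\begin{proof}
Consider $k$ labeled vertices with given colors and given $n_v$ and $\chi_v$. Put $n=\sum_vn_v$. Counting matchings of half-edges shows that we may sum over these data, with weight $(n-1)!!/(k!\prod_vn_v!)$ in place of $1/|\Aut\Gamma|$.

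Set $m_v=\max(n_v-2,1)$ and $m=\sum_vm_v$. Then $m_v\le\chi_v$, $m_v!\le n_v!$, $k\le m$, and $n\le m+2k\le3m$. Therefore
\[
(n-1)!!\le\sqrt{(m+2k)!}\le3^{3m/2}\sqrt{m!}\;k!.
\]
A multinomial coefficient is nondecreasing in each of its parts, so $\mu\ge r^{-m}m!/\prod_vm_v!$. Moreover, $c=\sup_p\sum_{j=0}^p\binom pj^{-1/8}$ is finite. Removing one vertex at a time shows that the sum of $\mu^{-1/8}$ over all choices of $(\chi_v)$ is at most $c^k$.

Write $\mu^{-1}=\mu^{-3/4}\mu^{-1/8}\mu^{-1/8}$. Apply the lower bound on $\mu$ to the first factor, sum the second over $(\chi_v)$, and bound the third by $1$. For fixed $k$, colors, and valences, the contribution is then at most $C^m(m!)^{-1/4}$, with $C=C(\Lambda,r)$. There are at most $(8r)^m$ such choices for each $m$, so the sum over $m$ converges. If $r=1$ and $k\ge2$, then $\mu\ge2g-2$, and the third factor is at most $(2g-2)^{-1/8}$.
\end{proof}

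\subsection{Behavior at the conifold point}

The next lemma is the conifold gap condition of Huang and Klemm~\cite{HK}. It is familiar for matrix models, and it has been proved for the Painlev\'e~I curve~\cite{ILZ} and for local $\mathbb P^2$~\cite{Br}. We prove it in the generality that we need.

\begin{lemma}\label{lem:gap}
In a conifold family, $s_0$ has a neighborhood $V'$ such that, for every $g\ge2$, the function $F_g-G_g(A)$ is bounded on $V'\setminus D$.
\end{lemma}

\begin{proof}
We may subtract $y_s(x)$ from $y$. Choose a local coordinate, still called $x$, in which $Q_{s_0}dx^2=x^2dx^2/4$ on a small disk. Consider the map $(w,t)\mapsto(w^2/4-t)(w')^2$, where $t\in\mathbb C$ and $w$ is holomorphic on the disk with bounded derivative. It takes values in the bounded holomorphic functions. Its derivative at $(x,0)$ is $(\xi,\tau)\mapsto x(x\xi)'/2-\tau$, which is invertible. The inverse function theorem gives a coordinate $w$ and a number $t$, both holomorphic in $s$ near $s_0$, with
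\[
Q_s\,dx^2=(w^2/4-t)\,dw^2.
\]
So near $x_0$ the curve is the Weber curve. We parametrize it by $w=u+t/u$. Then $\sigma(u)=t/u$ and $A=\pm2\pi it$.

Let $W(\delta)$ be the disjoint union of the annulus $|t|/\delta\le|u|\le\delta$ and the disks $|\zeta_a|\le\delta$ at the other ramification points. Fix small $\delta_0>\delta_1>\delta_2$, and choose $V'$ so that $|t|<\delta_2^2/16$ on it. Let $B'$ be $du\,du'/(u-u')^2$ on the annulus, the Airy kernel on the disks, and zero between different components.

The difference $B-B'$ is holomorphic on $W(\delta_0)^2$ and has zero periods around the annulus. Hence it equals $d_1d_2\Psi$ with $\Psi=\sum\Psi_{\mu\nu}e_\mu(z)e_\nu(z')$, where $e_\mu$ runs over $u^p$, $(t/u)^p$, and $\zeta_a^p$ for $p\ge1$. By (iii), $B-B'$ is uniformly bounded on $\partial W(\delta_0)\times\partial W(\delta_1)$, if we use $t/u$ as the coordinate on the inner circles. Cauchy's inequalities give $|\Psi_{\mu\nu}|\le C\delta_1^{-p-q}$, where $p$ and $q$ are the exponents of $e_\mu$ and $e_\nu$. Thus $\Psi$ is bounded on $W(\delta_2)^2$, uniformly in $s$.

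On the annulus, $B'$ gives the topological recursion of the Gaussian matrix model. We use two known facts about it. Its free energy is $G_g(A)$~\cite{IKT}. Its stable correlators with $n\ge1$ are odd under $\sigma$ in each variable and have poles only at $u=\pm\sqrt t$; their expansions in the $1/w_i$ count ribbon graphs, with weight $t$ for each face~\cite{Eyb}. These expansions contain only positive powers of $t$, and they converge for $|w_i|>2|t|^{1/2}$. So the correlators are uniformly bounded on $\partial W(\delta_2)$.

Now apply \eqref{eq:graph}, writing each sum of residues as an integral over $\partial W(\delta_2)$. The graph without edges contributes $G_g(A)$. There are finitely many other graphs, and each contributes a bounded function.
\end{proof}

\subsection{Local boundedness}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
Let $r$ be the number of ramification points. Apply \eqref{eq:graph} with the Airy kernel, and color each vertex by the ramification point at which its residues are taken.

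Choose radii $\rho_a=2R_a^3/3$ with $\sum_a\rho_a<\ell(\cS)$. Slightly larger flat disks are embedded and disjoint, so $\Psi$ is holomorphic on their products. Let $\Psi^{ab}_{pq}$ be its Taylor coefficients in $(\zeta_a,\zeta_b)$. Then
\[
T=1+\sum_{a,b}\sum_{p,q}|\Psi^{ab}_{pq}|\,R_a^pR_b^q<\infty.
\]
By \eqref{eq:airy}, a half-edge with index $d_h$ selects the exponent $p_h=2d_h+1$, and the exponents at a vertex $v$ add up to $3\chi_v$. If $v$ has color $a$, Lemma~\ref{lem:airy} therefore gives
\[
c_{g_v}(d)\le3^{n_v}\chi_v!\,\rho_a^{-\chi_v}\prod_{h\in v}R_a^{p_h}.
\]
Summing over the exponents, we see that a colored graph contributes at most
\[
\frac{(9T)^{e(\Gamma)}}{|\Aut\Gamma|\,\mu(\Gamma)}\prod_a\chi(a)!\,\rho_a^{-\chi(a)}.
\]
By Lemma~\ref{lem:sum}, the graphs with prescribed values $\chi(a)$ together contribute at most
\begin{equation}\label{eq:types}
C(T,r)\prod_a\chi(a)!\,\rho_a^{-\chi(a)}.
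\end{equation}

The radii may depend on the values $\chi(a)$. Put $\chi=2g-2$, and fix $L'>L$ and $\delta>0$ with $L'+r\delta<\ell(\cS)$. Let $\rho_a$ be the least positive multiple of $\delta$ that is at least $L'\chi(a)/\chi$. Only finitely many vectors of radii occur, so $T$ is bounded independently of $g$. The multinomial distribution with probabilities $\chi(a)/\chi$ has at most $(\chi+1)^r$ outcomes, and $(\chi(a))_a$ is the most likely one. Hence
\[
\prod_a\chi(a)!\,\bigl(\chi/\chi(a)\bigr)^{\chi(a)}\le(\chi+1)^r\chi!.
\]
Summing \eqref{eq:types} over all $(\chi(a))_a$ gives $|F_g|\le C(\chi+1)^{2r}\chi!\,(L')^{-\chi}$, and the theorem follows.
\end{proof}

\begin{lemma}\label{lem:bounded}
Under the hypothesis of Theorem~\ref{thm:family}, $\limsup_g\sup_K|f_g|^{1/g}\le1$ for every compact $K\subset M$.
\end{lemma}

\begin{proof}
The functions $v_g=g^{-1}\log|1+f_g|$ are plurisubharmonic. By \eqref{eq:G}, we have $|G_g(A)|\ge(2g-2)!\,|A|^{2-2g}/(2\pi^2)$. Since $|A|\le\ell$, Theorem~\ref{thm:bound} gives $\limsup_gv_g\le0$ at every point. Near any point of $M$, the bound \eqref{eq:types} holds with fixed small radii and bounded $T$. So the $v_g$ are locally uniformly bounded above. By Hartogs' lemma~\cite[Sections~1.6 and~2.6]{Ho}, for each $\varepsilon>0$ we have $v_g\le\varepsilon$ on $K$ for all large $g$.
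\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
By Lemma~\ref{lem:gap} and Riemann's extension theorem, $f_g/A^{2g-2}$ extends holomorphically to $V'$. In suitable linear coordinates, choose a closed polydisk $P\subset V'$ centered at $s_0$ whose distinguished boundary $P_0$ avoids $D$. Put $\delta=\min_{P_0}|A|$. The maximum principle gives
\[
|f_g(s)|\le\bigl(|A(s)|/\delta\bigr)^{2g-2}\sup_{P_0}|f_g|\qquad(s\in P\setminus D).
\]
By Lemma~\ref{lem:bounded}, $f_g$ is therefore exponentially small on the nonempty open subset of $P$ where $0<|A|<\delta/2$. Lemmas~\ref{lem:vitali} and~\ref{lem:bounded} extend this to every compact subset of $M$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

The metric $2|Q|^{1/2}|dx|$ is complete. It is flat away from the roots, where it has cone angle $3\pi$. Any two points are joined by a unique geodesic~\cite{St}. In particular, there are finitely many saddle connections, and the shortest ones join the closest pairs of roots.

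Let $L(Q)$ be the least distance between two roots. The open ball of radius $\rho\le L(Q)$ about a root is an embedded cone, and its preimage on the curve is the flat disk of radius $\rho$. Two such balls are disjoint when their radii add up to at most $L(Q)$. Thus
\begin{equation}\label{eq:ell}
\ell(\cS)\ge L(Q).
\end{equation}

An affine change of $x$ makes the differential $Q\,dx^2$ monic and centered. Distances between roots are continuous functions of the roots, even when roots coincide. So the monic centered polynomials of degree $N$ with simple roots and a unique closest pair form an open set $\Omega$.

\begin{lemma}\label{lem:path}
Every $Q\in\Omega$ is the endpoint $Q_1$ of a path $(Q_\tau)_{0<\tau\le1}$ in $\Omega$ that accumulates, as $\tau\to0$, at a polynomial with one double root and $N-2$ simple roots.
\end{lemma}

\begin{proof}
Let $I$ be the shortest saddle connection, with endpoints $a,b$ and length $L$. Let $L_2>L$ be the least distance between any other pair of roots. Choose a horizontal direction close to that of $I$, so that no saddle connection is horizontal or has a direction strictly between these two.

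We claim that no horizontal trajectory through an interior point of $I$ meets a root. Otherwise, translate $I$ horizontally until its interior first meets a root $c$. The swept parallelogram contains segments from $a$ and $b$ to $c$. One of them is a saddle connection whose direction lies strictly between the horizontal and that of $I$, which is a contradiction.

The horizontal trajectories issuing from the roots cut the plane into half-planes and strips. Each strip has one root on each of its two boundary lines. By the claim, $I$ crosses a single strip from one root to the other. Let $z$ be the vector from $a$ to $b$ in a flat coordinate on this strip. Such vectors, one for each strip, identify the differentials with a given strip decomposition with a product of upper half-planes~\cite[Proposition~4.9]{BS}. Replacing $z$ by $\tau z$, and keeping the other vectors fixed, thus defines a continuous path $Q_\tau$.

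Let $d_\tau$ be the distance for $Q_\tau$. The strip separates the plane into two convex sides that do not depend on $\tau$. So distances between roots on the same side are constant. A geodesic between roots on opposite sides crosses the strip once, along a vector $\tau z+\lambda$ with $\lambda$ real. Replacing this vector by $z+\lambda$, or conversely, shows that $|d_\tau-d_1|\le(1-\tau)L$ for every pair of roots. Consequently,
\[
d_\tau(a,b)=\tau L,\qquad d_\tau(p,q)\ge L_2-L+\tau L\quad\text{for every other pair }p,q.
\]
In particular, $Q_\tau\in\Omega$.

The largest distance between two roots is continuous, is homogeneous of positive degree in the roots, and vanishes only at $x^N$. It is bounded along the path, so the roots stay bounded. At an accumulation point, $a$ and $b$ coincide and all other pairs have distance at least $L_2-L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
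Let $\mathfrak g$ be the genus of the curve. The cycle $\gamma$ is nonseparating, so there is a symplectic basis with $\alpha$-cycles $\alpha_1=\gamma,\alpha_2,\dots,\alpha_{\mathfrak g}$. Let $B_\alpha$ be the kernel with zero periods on these cycles. We first treat $B=B_\alpha$.

Polynomials in $\Omega$ equipped with such $\alpha$-cycles form a covering space of $\Omega$. Let $M$ be the component that contains our curve. By \eqref{eq:ell}, we have $|A|=L(Q)\le\ell(\cS)$ throughout $M$.

Let $Q_0$ be the limit polynomial in Lemma~\ref{lem:path}. Let $V$ be a small ball about $Q_0$, and let $D\subset V$ be the discriminant locus. On $V\setminus D$ the closest pair is the colliding pair, and $\gamma$ is the vanishing cycle. The monodromy about $D$ is the Dehn twist along $\gamma$, which fixes every $\alpha_j$. Following the path into $V$, we can therefore lift $V\setminus D$ to $M$.

Conditions (i) and (ii) are clear. As the node forms, $B_\alpha$ converges away from the node to the normalized kernel of the normalization~\cite[Chapter~III]{Fay}, which gives (iii). Thus Theorem~\ref{thm:family} applies, and
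\begin{equation}\label{eq:frame}
F_g[B_\alpha]=G_g(A)\bigl(1+O(\theta^g)\bigr),
\end{equation}
uniformly near the given curve. This is the second assertion.

Now let $B$ be arbitrary. Let $du_1,\dots,du_{\mathfrak g}$ be the holomorphic differentials dual to the $\alpha$-cycles. Then
\[
B=B_\alpha+\sum_{i,j}\kappa_{ij}\,du_i\,du_j,\qquad
\kappa_{11}=\oint_\gamma\oint_\gamma B .
\]
Apply \eqref{eq:graph} with $B'=B_\alpha$ and $\Psi(z,z')=\sum\kappa_{ij}u_i(z)u_j(z')$. Each edge carries a matrix $\kappa$, and a vertex of genus $h$ and valence $n$ carries
\[
Y_{h,n}(i_1,\dots,i_n)=\Res\,u_{i_1}(z_1)\cdots u_{i_n}(z_n)\,\omega_{h,n}[B_\alpha].
\]

Vary the coefficients of $1,x,\dots,x^{\mathfrak g-1}$ in $Q$. The periods $A_i=\oint_{\alpha_i}y\,dx$ are local coordinates on this family, with $A_1=A$, and $\partial_i(y\,dx)=du_i$, where $\partial_i=\partial/\partial A_i$. The variational formula of~\cite[Section~5]{EO} and the Riemann bilinear relations give
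\[
Y_{h,n+1}(i,i_1,\dots,i_n)=\pm\,\partial_iY_{h,n}(i_1,\dots,i_n),
\qquad Y_{h,0}=F_h[B_\alpha]\quad(h\ge2).
\]
The sign is always the same. It has no effect, because each graph has an even number of half-edges.

Put $\chi=2h-2+n$. For $h\ge2$, formula \eqref{eq:G} gives
\begin{equation}\label{eq:derivative}
\partial_1^nG_h(A)=(-1)^n\,\frac{(2h-1)\,(\chi-1)!}{2\pi^2A^{\chi}}\sum_{k\ge1}k^{-2h}.
\end{equation}
Apply Cauchy's inequalities to \eqref{eq:frame} on a sufficiently small polydisk, and use $n!\,(2h-2)!\le\chi!$. Every derivative of order $n$ of $F_h[B_\alpha]-G_h(A)$ is then at most $C^{n+1}\theta_1^h\,\chi!\,|A|^{-\chi}$, for some $\theta_1<1$. For $h=0$ and $h=1$, the vertex weights are derivatives of the holomorphic functions $Y_{0,3}$ and $Y_{1,1}$. In all cases we obtain
\begin{equation}\label{eq:vertex}
|Y_{h,n}|\le C^{n+1}\,\chi!\,|A|^{-\chi}.
\end{equation}

Divide \eqref{eq:graph} by $(2g-2)!\,A^{2-2g}/(2\pi^2)$. By \eqref{eq:vertex} and Lemma~\ref{lem:sum} with $r=1$, the graphs with at least two vertices contribute $O(g^{-1/8})$. The graph with one vertex and $e$ loops has $2^ee!$ automorphisms, and its vertex has $h=g-e$ and $n=2e$. For fixed $e$, its contribution tends to $\kappa_{11}^e/(2^ee!)$, by \eqref{eq:derivative} and the estimate following it. By \eqref{eq:vertex}, this contribution is at most $C_1^{e+1}/e!$ for all $g$. Dominated convergence now gives the limit $\exp(\kappa_{11}/2)$, which completes the proof.
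\end{proof}

Theorem~\ref{thm:main} also identifies the first singularities in the Borel plane.

\begin{corollary}\label{cor:borel}
Under the hypothesis of Theorem~\ref{thm:main}, the Borel transform
$\widehat F(\xi)=\sum_{g\ge2}F_g\,\xi^{2g-3}/(2g-3)!$
has radius of convergence exactly $|A|$. If $B=B_\alpha$, then
\[
\widehat F(\xi)-\frac1{2\pi^2}\,\frac{\xi\,(3A^2-\xi^2)}{(A^2-\xi^2)^2}
\]
extends holomorphically to a disk of radius greater than $|A|$.
\end{corollary}

\begin{proof}
The first statement follows from the asymptotic formula. For the second, the rational function equals $\sum_{g\ge2}(2g-1)\xi^{2g-3}/(2\pi^2A^{2g-2})$. By \eqref{eq:G} and \eqref{eq:frame}, the coefficients of $\widehat F$ agree with these up to an exponentially small relative error.
\end{proof}

We have not proved the remaining parts of the conjectures in~\cite{GM,IM}, which concern the farther Borel singularities. For curves that are not polynomial, Theorem~\ref{thm:family} gives the predicted asymptotics for kernels with $\oint_\gamma B=0$, on the region attached to a conifold point where $|A|\le\ell(\cS)$. This region may be smaller than the one where $\gamma$ is shortest, because a closed saddle connection of length $l$ forces $\ell(\cS)\le l/2$.

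\end{document}
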